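\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\PML}{\operatorname{PML}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\acts}{\curvearrowright}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Super-rigidity for subgroups of mapping class groups]{Mixing Actions of Subgroups of Mapping Class Groups and Orbit Equivalence Super-Rigidity}
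\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove orbit equivalence super-rigidity for all mixing actions of a large class of subgroups of mapping class groups,
with no assumption on the other group or on its action.
The class is defined by commutation relations alone.
It contains the fundamental groups of non-positively curved graph manifolds and many groups generated by Dehn twists.
It also contains every virtually special group which is generated by a commuting chain of infinite order elements
and has neither a subgroup $F_2\times F_2$ nor an infinite abelian normal subgroup.
The main step is to show that measure equivalence detects the maximal product-like subgroups of an arbitrary subgroup of a mapping class group.
\end{abstract}

\section{Introduction}

Zimmer's Cocycle Super-Rigidity Theorem \cite{zimmer} shows that the orbits of an ergodic action of a higher rank group remember much of the group.
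Bader and Furman \cite[Theorem~1.3]{BF} found that for mixing actions the higher rank hypothesis can be replaced by a far softer one,
namely generation by a chain of commuting subgroups.
Their cocycles take values in an algebraic group, and their proof rests on the Noetherian property of that target.
In this paper we ask what a commuting chain gives when the cocycle comes from an orbit equivalence with a countable group about which nothing is known.

All groups acting on measure spaces below are countable, and the actions on $X$ and $Y$ preserve a standard probability measure.
We say that $\Gamma\acts X$ and $\Lambda\acts Y$ are \emph{virtually conjugate} if $\Lambda\acts Y$ is induced from an action $\Lambda_1\acts Y_1$ of a finite index subgroup,
and for some finite normal subgroups $F'\lhd\Gamma$ and $F\lhd\Lambda_1$ the actions $\Gamma/F'\acts X/F'$ and $\Lambda_1/F\acts Y_1/F$ are conjugate.
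A free ergodic action is \emph{super-rigid} if it is virtually conjugate to every free ergodic action, of any group, which is stably orbit equivalent to it.

We need two group theoretic notions.
An element $z\in\Gamma$ is \emph{connecting} if for every $\gamma\in\Gamma$ there are elements of infinite order
\[ z=z_0,\ z_1,\ \ldots,\ z_n=\gamma z\gamma^{-1} \]
such that $z_{i-1}$ commutes with $z_i$ for each $i$.
If $\Gamma$ is generated by elements of infinite order whose commutation graph is connected, then each of them is connecting.
A group is \emph{split} if it has two commuting normal subgroups $A$ and $B$ with $A$ infinite and $B$ non-amenable.
The basic examples are $F_2\times F_2$ and any non-amenable group with infinite center.
By a mapping class group we mean that of a connected orientable surface of finite type.

\begin{theorem}[Super-rigidity of mixing actions] \label{main}
Let $\Gamma$ be a group which virtually embeds in a mapping class group.
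Assume that $\Gamma$ has a connecting element $z$ whose centralizer is non-amenable and of infinite index.
Assume that this centralizer is commensurable with every split subgroup of $\Gamma$ which virtually contains it.

Then every free mixing action $\Gamma\acts X$ is super-rigid.
If $\Gamma$ has no non-trivial finite normal subgroup, then every free action which is orbit equivalent to $\Gamma\acts X$ is conjugate to it.
\end{theorem}

Here and below, mixing is used only through the ergodicity of every element of infinite order.
The group $\Gamma$ need not be finitely generated, undistorted or normal in the mapping class group.
Right-angled Artin groups embed in mapping class groups \cite{koberda}.
Hence the first hypothesis holds for all virtually special groups \cite{HW1}, for finitely generated Coxeter groups \cite{HW2}, and for all their subgroups.
In the absence of $F_2\times F_2$ the conditions on the centralizer take care of themselves.

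\begin{cor} \label{nosquare}
Let $\Gamma$ be a group which virtually embeds in a mapping class group and has a connecting element.
Assume that $\Gamma$ contains neither $F_2\times F_2$ nor an infinite abelian normal subgroup.
Then the conclusions of Theorem~\ref{main} hold for $\Gamma$.
\end{cor}

\begin{cor}[Groups generated by twists] \label{twists}
Let $\calC$ be a set of curves on a surface $S$ whose disjointness graph is connected, and let $c\in\calC$ cross some member of $\calC$.
Assume that every curve of $S$ other than $c$ crosses either $c$ or a member of $\calC$ disjoint from $c$.
Let $\Gamma<\Mod(S)$ be generated by arbitrary non-zero powers of the Dehn twists about the members of $\calC$.
Then the conclusions of Theorem~\ref{main} hold for $\Gamma$.
\end{cor}

\begin{cor}[Graph manifolds] \label{graph}
Let $\Gamma$ be the fundamental group of a compact orientable non-geometric graph manifold which admits a non-positively curved metric.
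Then the conclusions of Theorem~\ref{main} hold for $\Gamma$.
Assume further that some torus of the JSJ decomposition separates.
If $\Gamma\acts X$ is free and mixing, $\Lambda\acts Y$ is free and ergodic, and $L^\infty(X)\rtimes\Gamma\simeq L^\infty(Y)\rtimes\Lambda$,
then the two actions are conjugate.
\end{cor}

Super-rigidity of \emph{all} free ergodic actions is known for some particular subgroups of mapping class groups:
the full group by Kida \cite{kida-annals}, surface braid groups and Torelli groups by Chifan and Kida \cite{CK}, and handlebody groups by Hensel and Horbez \cite{HeHo}.
These proofs end by computing the automorphisms of a suitable complex of curves.
Nothing of the kind is available for a general subgroup, and indeed right-angled Artin groups have many ergodic actions which are not super-rigid \cite[Proposition~4.2]{HH}.
For Bernoulli actions of groups generated by a commuting chain, super-rigidity follows from the work of Popa \cite{popa-gap}, see \cite[Theorem~3]{HHI}.

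Some hypothesis on centralizers is needed in Theorem~\ref{main}.
Realize $F_2\times F_2$ as a lattice in $G=\PSL_2(\bbR)^2$ and let $\Lambda<G$ be an irreducible lattice.
Then $F_2\times F_2$ has connecting elements, while its action on $G/\Lambda$ is mixing and not super-rigid.
Monod and Shalom \cite{MS} exclude such examples by requiring the unknown action to be mildly mixing.
Under an assumption of that type we only need to exclude the split groups themselves.

\begin{theorem}[Rigidity with a two-sided assumption] \label{twosided}
Let $\Gamma$ be a non-amenable group which virtually embeds in a mapping class group.
Assume that $\Gamma$ has a connecting element and that no finite index subgroup of $\Gamma$ is split.

Let $\Gamma\acts X$ be a free mixing action.
Let $\Lambda\acts Y$ be a free action in which every infinite subgroup of $\Lambda$ is ergodic.
If the two actions are stably orbit equivalent, then they are virtually conjugate.
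\end{theorem}

The closest earlier work is that of Horbez, Huang and Ioana \cite[Theorem~2]{HHI} on one-ended centerless right-angled Artin groups,
and its counterpart for graph products by Escalier and Horbez \cite[\S15]{EH}.
Both ask for less ergodicity on $X$ than we do, and both assume that $\Lambda\acts Y$ is mildly mixing.
We follow the plan of \cite{HHI}: recognize the maximal product subgroups, untwist the cocycle on one element, and propagate along the chain.

The new points are in the first two steps.
Theorem~\ref{psi} recognizes the maximal split subgroups of an \emph{arbitrary} subgroup of a mapping class group,
and makes the unknown group $\Lambda$ act on the set of these.
It uses the boundary argument of Adams \cite{adams} and Kida \cite{kida-memoir}, metric ergodicity as in \cite[\S7]{BF}, and the self-coupling construction of Furman \cite{furman-me}.
This action of $\Lambda$ is Noetherian only up to finite index, and there is no ergodicity assumption on $Y$ with which to repair that.
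In \S\ref{s:completion} we encode the defect in a totally disconnected locally compact group, and use the tidy subgroups of Willis \cite{willis} to show that it is harmless for a central element.
The last step is a discrete version of the initial object argument of \cite{BF}, and is close to the weak mixing argument of Popa \cite{popa-rigid}.

Our theorems concern orbit equivalence cocycles and not arbitrary cocycles.
We also do not determine which mixing actions are super-rigid when all maximal split subgroups are centerless.
In that case we prove only Theorem~\ref{twosided}.

\section{Parabolic subgroups} \label{s:parabolic}

For the rest of the paper we fix a connected orientable surface $S$ of finite type, without boundary and of negative Euler characteristic.
This loses no generality, since a mapping class group of a surface with boundary embeds in one of a larger surface without boundary.
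A curve is an isotopy class of essential simple closed curves.
We let $G^0<\Mod(S)$ be the finite index normal subgroup which fixes the punctures and acts trivially on $H_1(S;\bbZ/3)$.

For $H<G^0$ we let $\Fix(H)$ be the set of curves fixed by $H$.
The curves of $\Fix(H)$ which cross no curve of $\Fix(H)$ form the \emph{canonical reduction multicurve} $r(H)$, which may be empty.
We use the following facts of Ivanov \cite[Theorems~1.2, 5.9, 8.9 and Chapter~7]{ivanov} and McCarthy \cite{mccarthy}; see also \cite[\S1.1]{HeHo}.
\begin{enumerate}[label=(M\arabic*)]
\item $G^0$ is torsion-free. If a non-zero power of $g\in G^0$ fixes a curve, then so does $g$.
\item The stabilizer in $G^0$ of a multicurve preserves each complementary component $K$, and its restriction homomorphism $\pi_K$ to $\Mod(K)$ has torsion-free image.
\item For $H<G^0$ and a component $K$ of $S-r(H)$, the group $\pi_K(H)$ is trivial or contains a pseudo-Anosov class. In the second case we call $K$ \emph{active}.
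The normalizer in $\Mod(K)$ of the group generated by a pseudo-Anosov class is virtually cyclic.
\item A subgroup of $G^0$ is abelian or contains $F_2$.
\end{enumerate}
We also note that two elements $g,h\in G^0$ which fix a multicurve commute as soon as
\begin{equation} \label{cyclic}
\langle \pi_K(g),\pi_K(h)\rangle \text{ is cyclic for every complementary component } K.
\end{equation}
Indeed, $g$ and $h$ are products of classes $g_K$ and $h_K$ supported on the various components,
and $g_K,h_K$ lie in a central extension of a cyclic group by boundary twists.

We now fix an arbitrary subgroup $\Delta<G^0$.
The symbols $N(\cdot)$ and $C(\cdot)$ always denote normalizers and centralizers in $\Delta$.
A subgroup of $\Delta$ is \emph{parabolic} if it is the pointwise stabilizer $\Delta_F$ of a set of curves $F$.

\begin{lemma} \label{parabolic}
Let $P$ and $R$ be parabolic subgroups of $\Delta$.
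\begin{enumerate}[label=(\alph*)]
\item Parabolic subgroups form a countable family, closed under conjugation and intersection, in which chains have bounded length.
\item If a non-zero power of $g\in\Delta$ lies in $P$ then $g\in P$.
\item $N(P)=\Delta_{r(P)}$.
\item If $R$ is a normal subgroup of $P$ then $N(P)<N(R)$.
\item The intersection of the kernels of $\pi_K:N(P)\to\Mod(K)$, taken over the active components of $P$, centralizes $P$.
\item Every amenable subgroup $A<\Delta$ is central in $N(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $P=\Delta_{\Fix(P)}$.
By (M3), $\Fix(P)$ consists of $r(P)$ and the curves of the inactive components, so it is the set of curves carried by an essential subsurface.
There are countably many such subsurfaces and their chains have bounded length. This gives (a), and (b) follows from (M1).

An element of $N(P)$ permutes $r(P)$, so by (M1) it lies in $\Delta_{r(P)}$.
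Conversely, an element of $\Delta_{r(P)}$ preserves each complementary component, hence it preserves $\Fix(P)$ and normalizes $P$. This is (c).

In the situation of (d), a curve of $r(R)$ is fixed by $P$ according to (c), and it crosses no curve of $\Fix(R)\supset\Fix(P)$.
Thus $r(R)\subset r(P)$, and (d) follows from (c).

Part (e) follows from (\ref{cyclic}).
For (f), note that $A$ is abelian by (M4) and that $N(A)$ fixes $r(A)$.
If $K$ is active for $A$ then $\pi_K(A)$ is cyclic by (M2) and (M3), and for the same reason so is $\pi_K(N(A))$.
On the other components $A$ is trivial. So (\ref{cyclic}) applies again.
\end{proof}

\begin{lemma} \label{splitcrit}
Let $H<\Delta$ be non-amenable.
If some non-trivial normal subgroup $R\lhd H$ has non-trivial centralizer in $H$, then $H$ is split.
\end{lemma}

\begin{proof}
If $R$ is non-amenable, take $A=C(R)\cap H$ and $B=R$.
Otherwise take $A=R$ and $B=H$, using Lemma~\ref{parabolic}(f).
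\end{proof}

\section{Measured couplings} \label{s:couplings}

A \emph{$(\Gamma,\Lambda)$-coupling} is a non-zero $\sigma$-finite standard measure space $(\Omega,\mu)$ with commuting measure preserving free actions of $\Gamma$ and $\Lambda$,
each having a fundamental domain of finite measure.
We write $\mu$ also for the induced measures on quotients, and we ignore null sets.
If two free ergodic actions $\Gamma\acts X$ and $\Lambda\acts Y$ are stably orbit equivalent,
then there is a coupling for which, up to scaling the measures, $X\simeq\Omega/\Lambda$ as a $\Gamma$-space and $Y\simeq\Omega/\Gamma$ as a $\Lambda$-space.
For an orbit equivalence the two quotients have the same measure \cite[\S3]{furman-oe}.

We first consider a $(\Delta,\Delta)$-coupling $\Sigma$.
The following is a pointwise variant of the embedding relations of Popa and Sako \cite{sako}.

\begin{defn}
Let $A,H<\Delta$.
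A measurable set $U\subset\Sigma$ is an \emph{$(A,H)$-set} if for all $a\in A$ and $h\in\Delta$,
\[ \mu\bigl((a,h)U\cap U\bigr)>0 \quad\Longrightarrow\quad h\in H. \]
We write $A\prec_\sigma H$ if $\sigma$ lies in the essential union of all $(A,H)$-sets.
\end{defn}

This relation will be used for countably many pairs only, so it is defined for a.e.\ $\sigma$.
The intersection of an $(A,H)$-set and an $(A,H')$-set is an $(A,H\cap H')$-set.
By Lemma~\ref{parabolic}(a) there is therefore a smallest parabolic subgroup $P_A(\sigma)$ with $A\prec_\sigma P_A(\sigma)$.

\begin{lemma} \label{support}
For $a\in N(A)$ and $h\in\Delta$ we have $P_A((a,h)\sigma)=hP_A(\sigma)h^{-1}$.
In particular $N(A)\prec_\sigma N(P_A(\sigma))$.
If $A$ is infinite then $P_A(\sigma)\neq 1$ for a.e.\ $\sigma$.
\end{lemma}

\begin{proof}
The element $(g,h)$ takes $(A,H)$-sets to $(gAg^{-1},hHh^{-1})$-sets. This gives the formula.
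By the formula, the level set $\{P_A=P\}$ is an $(N(A),N(P))$-set.

Assume $U$ is a non-null $(A,1)$-set.
We may shrink $U$ into a fundamental domain of the first action.
Then its image in $\Sigma/(1\times\Delta)$ has pairwise disjoint $A$-translates.
This quotient has finite measure, so $A$ is finite.
\end{proof}

Now let $\Omega$ be a $(\Delta,\Lambda)$-coupling.
Then $\Sigma=(\Omega\times\Omega)/\Lambda$ is a $(\Delta,\Delta)$-coupling, and we write $\prec_{\omega,\omega'}$ for its relation at the class of $(\omega,\omega')$.

\begin{lemma} \label{cycle}
Let $n\geq2$ and let $H_1,\ldots,H_{n+1}$ be parabolic subgroups.
Assume that on a non-null subset of $\Omega^n$,
\[ H_1\prec_{\omega_1,\omega_2}H_2\prec_{\omega_2,\omega_3}\cdots\prec_{\omega_{n-1},\omega_n}H_n\prec_{\omega_n,\omega_1}H_{n+1}. \]
Then $H_1<H_{n+1}$.
\end{lemma}

\begin{proof}
There is a non-null $U\subset\Omega^n/\Lambda$ whose projection to the $i$-th pair of coordinates in the display lies in an $(H_i,H_{i+1})$-set, for every $i$.
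Suppose $g_1\in H_1$ and $(g_1,\ldots,g_n)U\cap U$ is non-null.
Preimages of null sets under these projections are null, so we get in turn $g_2\in H_2,\ldots,g_n\in H_n$ and $g_1\in H_{n+1}$.

The quotient of $\Omega^n/\Lambda$ by the last $n-1$ copies of $\Delta$ has a finite measure, invariant under the first copy.
We have shown that the translates of the image of $U$ by representatives of $H_1/(H_1\cap H_{n+1})$ are disjoint.
So $H_1\cap H_{n+1}$ has finite index in $H_1$, and Lemma~\ref{parabolic}(b) applies.
\end{proof}

\section{Amenability and split subgroups} \label{s:amenability}

Let $K$ be a surface carrying a pseudo-Anosov class.
We denote by $\calF(K)$ the countable set of non-empty finite sets of curves of $K$, and by $\partial\calC(K)$ the boundary of its curve graph.
We denote by $\PML(K)$ the compact space of projective measured laminations.

\begin{theorem}[Klarreich \cite{klarreich}, Kida {\cite[Chapters~3 and 4]{kida-memoir}}] \label{kida}
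There are $\Mod(K)$-equivariant Borel maps
\[ \PML(K)\to\calF(K)\sqcup\partial\calC(K) \quad\text{and}\quad \partial\calC(K)^{(3)}\to\calF(K), \]
where $\partial\calC(K)^{(3)}$ is the space of triples of distinct points.
Moreover, the action on $\partial\calC(K)$ is amenable for every quasi-invariant probability measure $\eta$.
That is, there are Borel maps $p_n:\partial\calC(K)\to\Prob(\Mod(K))$ with $\|p_n(g\xi)-gp_n(\xi)\|_1\to0$ for every $g$ and $\eta$-a.e.\ $\xi$.
\end{theorem}

We also need a theorem of Kaimanovich \cite{kaimanovich} and Zimmer, in the form given in \cite[Theorem~4.6]{BF}.
Every countable group $A$ has a measure class preserving action on a standard probability space $D$ which is amenable and \emph{metrically ergodic}.
The latter means that every measurable equivariant map from $D$ to a separable metric space with an isometric $A$-action is essentially constant.

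The next proposition says that commuting subgroups on one side of a coupling force commuting subgroups on the other side.

\begin{prop} \label{key}
Let $\Sigma$ be a $(\Delta,\Delta)$-coupling.
Let $A,B<\Delta$ commute, and assume that $B$ is non-amenable.
Then $C(P_A(\sigma))$ is non-amenable for a.e.\ $\sigma$.
\end{prop}

\begin{proof}
Fix a parabolic subgroup $P$ for which $\Sigma_P=\{P_A=P\}$ is non-null, and set $H=N(P)$.
By Lemma~\ref{support}, $\Sigma_P$ is invariant under $AB\times H$, and $\Sigma_P/H$ embeds in $\Sigma/(1\times\Delta)$.
So $H$ has a fundamental domain $X'\subset\Sigma_P$ of finite measure.

Let $D$ be an amenable and metrically ergodic $A$-space.
A measurable map $f$ from $D\times\Sigma_P$ to an $H$-space will be called \emph{admissible} if
\[ f(ad,(a,h)\sigma)=hf(d,\sigma)\qquad (a\in A,\ h\in H). \]
Fix an active component $K$ of $P$. The group $H$ acts through $\pi_K$ on the spaces attached to $K$.

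We claim that every admissible map $f$ to $\calF(K)\sqcup\{*\}$, where $*$ is an added fixed point, is equal to $*$ a.e.
Let $V$ be the space of $H$-equivariant measurable maps $\Sigma_P\to\calF(K)\sqcup\{*\}$.
The measure of the subset of $X'$ on which two maps differ is a separable $A$-invariant metric on $V$.
The map $D\to V$ defined by $f$ is equivariant, so $f$ does not depend on $d$.
Suppose that a level set $U=\{f=F\}\subset\Sigma_P$, with $F\in\calF(K)$, is non-null.
If $a\in A$, $h\in\Delta$ and $(a,h)U\cap U$ is non-null, then $h\in H$ and $hF=F$.
By (M1), $h$ then fixes every $c\in F$.
Thus $U$ is an $(A,\Delta_c)$-set, and $P<\Delta_c$ by the minimality of $P$.
This is impossible because $K$ is active, and the claim follows.

A non-zero finite measure on $\calF(K)$ determines an element of $\calF(K)$, the union of its atoms of maximal mass.
Hence every admissible map to finite measures on $\calF(K)$ vanishes a.e.

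The action of $A$ on $D\times(\Sigma_P/H)$ is amenable, being an extension of an amenable action.
So there is an admissible map to $\Prob(\PML(K))$.
Pushing it forward by the first map of Theorem~\ref{kida}, we get an admissible map to $\Prob(\partial\calC(K))$.
For any admissible map $\nu$ to $\Prob(\partial\calC(K))$, the second map of Theorem~\ref{kida} shows that $\nu^{\otimes3}$ gives no mass to distinct triples.
Thus $\nu$ is a.e.\ carried by at most two points.

Admissible maps are closed under countable convex combinations.
So we can choose $\nu$ for which the subset of $D\times X'$ where $\nu$ has two atoms has maximal measure.
For any other admissible $\nu'$, comparison with $(\nu+\nu')/2$ shows that the atoms of $\nu'$ are a.e.\ among those of $\nu$.
Since $B$ commutes with $A$, this applies to $\nu'(d,\sigma)=\nu(d,(b^{\pm1},1)\sigma)$ for every $b\in B$.
So the set of atoms of $\nu$ is $B$-invariant.
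Taking the uniform measure on this set and fixing a generic $d$, we obtain a $B$-invariant and $H$-equivariant map
\[ \nu_K:\Sigma_P\to\Prob(\partial\calC(K)). \]

Choose a quasi-invariant measure $\eta$ dominating $\int_{X'}\nu_K\,d\mu$, and let $p_n$ be as in Theorem~\ref{kida}.
Set $q_n^K(\sigma)=\int p_n\,d\nu_K(\sigma)$.
Let $H_0$ be the kernel of $H\to\prod_K\Mod(K)$, the product being over all active components.
By choosing coset representatives we get an $H$-equivariant map $\prod_K\Mod(K)\to H/H_0$.
Pushing $\bigotimes_Kq_n^K$ forward by it gives $B$-invariant maps $q_n:\Sigma_P\to\Prob(H/H_0)$ such that
\[ \|q_n((1,h)\sigma)-hq_n(\sigma)\|_1\to0 \quad\text{for every } h\in H \text{ and a.e.\ }\sigma. \]
For an $H_0$-invariant function $\phi\in L^\infty(\Sigma_P)$ put
\[ M_n(\phi)=\frac1{\mu(X')}\int_{X'}\sum_{h\in H/H_0}q_n(\sigma)(h)\,\phi((1,h^{-1})\sigma)\,d\mu(\sigma). \]
Translating $\phi$ by $b\in B$ amounts to integrating the same integrand over another fundamental domain of $H$.
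The integrand is bounded and asymptotically $H$-invariant, so by dominated convergence the change in $M_n(\phi)$ tends to $0$.
A limit point of $(M_n)$ is therefore a $B$-invariant mean on $L^\infty(\Sigma_P)^{H_0}$.

If $H_0$ were amenable, averaging over $H_0$ would extend this to a $B$-invariant mean on $L^\infty(\Sigma_P)$.
Since $B$ acts freely on $\Sigma_P$ with a fundamental domain, $B$ would be amenable.
So $H_0$ is non-amenable, and $H_0<C(P)$ by Lemma~\ref{parabolic}(e).
\end{proof}

We let $\calQ$ be the set of maximal split subgroups of $\Delta$.

\begin{cor} \label{maxsplit}
Every split subgroup of $\Delta$ is contained in a member of $\calQ$.
Every $Q\in\calQ$ is a self-normalizing parabolic subgroup, of the form $N(P)$ with $P\neq1$ parabolic and $C(P)$ non-amenable.
For every $(\Delta,\Delta)$-coupling $\Sigma$, every $Q\in\calQ$ and a.e.\ $\sigma\in\Sigma$ there is $Q'\in\calQ$ with $Q\prec_\sigma Q'$.
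\end{cor}

\begin{proof}
The subgroups $N(P)$ of the stated form are split, and they are parabolic by Lemma~\ref{parabolic}(c).
Let $H$ be split, with commuting normal subgroups $A$ and $B$.
By Lemma~\ref{support} and Proposition~\ref{key}, for a.e.\ $\sigma$ the group $N(P_A(\sigma))$ has the stated form and $H\prec_\sigma N(P_A(\sigma))$.

Apply this first to $\Sigma=\Delta$ with the action $(g,h)x=gxh^{-1}$, for which $\prec_1$ is inclusion.
We see that every split subgroup lies in one of the stated form.
Since chains of parabolic subgroups have bounded length, it lies in a maximal one, and the members of $\calQ$ have the stated form.
If $Q=N(P)$ then $N(Q)<N(P)=Q$ by Lemma~\ref{parabolic}(d).
The last assertion follows by returning to a general $\Sigma$.
\end{proof}

\section{The action on maximal split subgroups} \label{s:action}

The group $\Delta$ acts on the countable set $\calQ$ by conjugation.
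By Corollary~\ref{maxsplit}, the pointwise stabilizer of $E\subset\calQ$ is the parabolic subgroup $\Delta_E=\bigcap_{Q\in E}Q$, with $\Delta_\emptyset=\Delta$.
We give $\Sym(\calQ)$ the topology of pointwise convergence.

\begin{theorem} \label{psi}
Let $\Lambda$ be a countable group and let $\Omega$ be a $(\Delta,\Lambda)$-coupling.
Then there are an action of $\Lambda$ on $\calQ$ and a measurable map $\psi:\Omega\to\Sym(\calQ)$ such that for all $g\in\Delta$, $\lambda\in\Lambda$ and a.e.\ $\omega$,
\[ \psi((g,\lambda)\omega)=\lambda\,\psi(\omega)\,g^{-1}. \]
They can be chosen so that $\Omega_E=\{\omega~|~\psi(\omega)\text{ fixes }E\text{ pointwise}\}$ is non-null for every finite $E\subset\calQ$.
\end{theorem}

\begin{proof}
Fix $Q\in\calQ$.
By Corollary~\ref{maxsplit}, for a.e.\ $(\omega,\omega')$ there are $Q',Q''\in\calQ$ with $Q\prec_{\omega,\omega'}Q'\prec_{\omega',\omega}Q''$.
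By Lemma~\ref{cycle} and maximality, $Q''=Q$.
If also $Q\prec_{\omega,\omega'}Q_1'$ with $Q'_1\in\calQ$, then $Q'\prec_{\omega',\omega}Q\prec_{\omega,\omega'}Q_1'$, and so $Q'=Q'_1$.
Thus $Q\mapsto Q'$ is a well defined permutation $\theta(\omega,\omega')$ of $\calQ$, with inverse $\theta(\omega',\omega)$.
The case $n=3$ of Lemma~\ref{cycle} gives, a.e.,
\[ \theta(\omega',\omega'')\,\theta(\omega,\omega')=\theta(\omega,\omega''). \]
By construction, $\theta(\lambda\omega,\lambda\omega')=\theta(\omega,\omega')$ and $\theta(g\omega,\omega')=\theta(\omega,\omega')g^{-1}$.

We conclude as in \cite{furman-me}.
For a generic $\omega_0$ set $\psi(\omega)=\theta(\omega,\omega_0)$, so that $\theta(\omega,\omega')=\psi(\omega')^{-1}\psi(\omega)$.
The $\Lambda$-invariance of $\theta$ says that $\psi(\lambda\omega)\psi(\omega)^{-1}$ is essentially independent of $\omega$.
This permutation defines the action of $\lambda$.

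For a.e.\ $\omega_1$, every neighborhood of $\psi(\omega_1)$ has non-null preimage.
Fix such a point, replace $\psi$ by $\psi(\omega_1)^{-1}\psi$, and conjugate the $\Lambda$-action accordingly.
This gives the last assertion.
\end{proof}

We write $\Lambda_E$ for the pointwise stabilizer of $E$ in $\Lambda$.

\begin{lemma} \label{index}
The following hold for a.e.\ $\omega$ and all finite sets $E\subset E'\subset\calQ$.
The group $\Delta_E$ is finite if and only if $\Lambda_{\psi(\omega)E}$ is finite.
The index $[\Delta_E:\Delta_{E'}]$ is finite if and only if $[\Lambda_{\psi(\omega)E}:\Lambda_{\psi(\omega)E'}]$ is finite.
Both statements hold also with the identity in place of $\psi(\omega)$.
\end{lemma}

\begin{proof}
Let $f\in\Sym(\calQ)$ be such that all the sets $W_E=\{\psi|_E=f|_E\}$ are non-null.
This holds for the identity and for $f=\psi(\omega)$ with $\omega$ generic.
The set $W_E$ is invariant under $\Delta_E\times\Lambda_{fE}$.
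It is disjoint from its translates by the other elements of $\Delta$, and from its translates by the other elements of $\Lambda$.
So it is a $(\Delta_E,\Lambda_{fE})$-coupling, and the first statement follows.

The translates of $W_{E'}$ by representatives of $\Lambda_{fE}/\Lambda_{fE'}$ are disjoint $\Delta_{E'}$-invariant subsets of $W_E$. Hence
\begin{equation} \label{covolume}
[\Lambda_{fE}:\Lambda_{fE'}]\,\mu(W_{E'}/\Delta_{E'})\ \leq\ [\Delta_E:\Delta_{E'}]\,\mu(W_E/\Delta_E).
\end{equation}
The same inequality holds with the two groups interchanged, and the second statement follows.
\end{proof}

\section{Invariant partitions} \label{s:partitions}

The standing data of this section are
\begin{itemize}
\item countable groups $\Gamma$ and $\Lambda$,
\item a $(\Gamma,\Lambda)$-coupling $\Omega$, with quotients $X=\Omega/\Lambda$ and $Y=\Omega/\Gamma$,
such that every element of infinite order of $\Gamma$ is ergodic on $X$.
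\end{itemize}
Mapping class groups play no role here.
The next notion is a discrete analogue of the bi-algebraic and bi-proper representations of \cite[\S9, \S12]{BF}.

\begin{defn}
A \emph{$\Lambda$-partition} is a countable partition of $\Omega$ into non-null measurable sets which are permuted by $\Lambda$ with finite stabilizers.
An element of infinite order $t\in\Gamma$ is \emph{untwisted} if it preserves some $\Lambda$-partition.
\end{defn}

\begin{lemma} \label{finest}
If $t$ is untwisted, then there is a $t$-invariant $\Lambda$-partition $\xi_t$ which refines all the others, and $\Lambda$ is transitive on its atoms.
\end{lemma}

\begin{proof}
Let $\xi$ be a $t$-invariant $\Lambda$-partition.
The $\Lambda$-orbits of atoms define a countable partition of $X$ which is preserved by $t$.
Since $X$ has finite measure, each part is invariant under a non-zero power of $t$, and so it is conull.
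Thus $\Lambda$ is transitive on the atoms of $\xi$.

Choose $\xi_t$ with stabilizers of minimal order.
For any other $\xi$, the common refinement $\xi_t\vee\xi$ is again a $t$-invariant $\Lambda$-partition.
It is therefore transitive, and its stabilizers are no smaller than those of $\xi_t$. So it equals $\xi_t$.
\end{proof}

\begin{prop} \label{propagate}
Assume that some connecting element of $\Gamma$ is untwisted.
Then $\Gamma\acts X$ and $\Lambda\acts Y$ are virtually conjugate.
If moreover $\mu(X)=\mu(Y)$ and $\Gamma$ has no non-trivial finite normal subgroup, then they are conjugate.
\end{prop}

\begin{proof}
If $t$ is untwisted then so are its conjugates, and $\gamma\xi_t=\xi_{\gamma t\gamma^{-1}}$.
In particular, an element $u$ of infinite order which commutes with $t$ preserves $\xi_t$.
So $u$ is untwisted and $\xi_u$ refines $\xi_t$. By symmetry, $\xi_u=\xi_t$.
If $t$ is also connecting, it follows that $\xi_{\gamma t\gamma^{-1}}=\xi_t$ for every $\gamma$. Thus $\xi_t$ is $\Gamma$-invariant.

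Let $W$ be an atom of $\xi_t$ and let $F<\Lambda$ be its stabilizer.
Then $X\simeq W/F$, so $\mu(W)=|F|\,\mu(X)$.
The formula $\gamma W=\delta(\gamma)^{-1}W$ defines a homomorphism $\delta:\Gamma\to N_\Lambda(F)/F$.
Its kernel $F'$ preserves the finite measure set $W$, hence it is finite.
Let $\Lambda_1<N_\Lambda(F)$ be the preimage of $\delta(\Gamma)$.
The $\Gamma$-orbits of atoms correspond to the cosets in $\Lambda/\Lambda_1$.
Therefore $Y$ is induced from the $\Lambda_1$-space $Y_1=\Gamma W/\Gamma\simeq W/F'$, and
\[ \mu(Y)=[\Lambda:\Lambda_1]\,\frac{|F|}{|F'|}\,\mu(X). \]
In particular $\Lambda_1$ has finite index.
The identifications $X/F'\simeq W/(F'\times F)\simeq Y_1/F$ intertwine the two actions through $\delta$.
Finally, if $\mu(X)=\mu(Y)$ and $F'=1$, the displayed formula forces $F=1$ and $\Lambda_1=\Lambda$.
\end{proof}

\section{Locally compact completions} \label{s:completion}

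It remains to find one untwisted element.
We keep the data of \S\ref{s:partitions} and add
\begin{itemize}
\item a finite index normal subgroup $\Delta\lhd\Gamma$, identified with a subgroup of $G^0$,
\item a $\Lambda$-action on $\calQ$ and a map $\psi$ given by Theorem~\ref{psi} for $\Omega$, viewed as a $(\Delta,\Lambda)$-coupling,
\item a finite set $E_0\subset\calQ$.
\end{itemize}
Note that every non-trivial subgroup of $\Delta$ is ergodic on $X$.

Let $E\supset E_0$ be a finite subset of $\calQ$ with $P=\Delta_E\neq1$, and let $J\subset\calQ$ be the fixed point set of $P$. Define
\begin{gather*}
N=\{g\in\Delta_{E_0}~|~gJ=J\},\qquad \Lambda'=\{\lambda\in\Lambda_{E_0}~|~\lambda J=J\},\\
\Omega'=\{\omega\in\Omega_{E_0}~|~\psi(\omega)J=J\}.
\end{gather*}
Since $\Delta_J=P$, we have $N=N(P)\cap\Delta_{E_0}$, and $N/P$ is a subgroup of $\Sym(J)$.
We let $L(E)$ be the closure of the image of $\Lambda'$ in $\Sym(J)$.

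\begin{prop} \label{completion}
The group $L=L(E)$ is totally disconnected and locally compact, and the pointwise stabilizer $L_E$ is a compact open subgroup.
The group $N/P$ is a cocompact lattice in $L$.
The space $\Omega$ is the disjoint union of the sets $\lambda\Omega'$, $\lambda\in\Lambda/\Lambda'$,
and $\chi(\omega)=\psi(\omega)|_J$ lies in $L$ for a.e.\ $\omega\in\Omega'$.
\end{prop}

\begin{proof}
By Lemma~\ref{parabolic}(b), $J$ is the set of points with finite $\Delta_E$-orbit.
By Lemma~\ref{index} it is also the set of points with finite $\Lambda_E$-orbit,
and for a.e.\ $\omega$ the set $\psi(\omega)J$ consists of the points with finite $\Lambda_{\psi(\omega)E}$-orbit.
It follows that $\Lambda_E<\Lambda'$ and $\Omega_E\subset\Omega'$.
The open subgroup $L_E$ is the closure of the image of $\Lambda_E$. It has finite orbits on $J$, so it is compact.

Let $E'$ be finite with $E\subset E'\subset J$.
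The set $\Omega_{E'}$ is non-null and $P$-invariant, so the ergodicity of $P$ gives $\Lambda\Omega_{E'}=\Omega$.
A translate $\lambda\Omega'$ meets $\Omega'$ only if $\lambda\in\Lambda'$.
We obtain the stated decomposition of $\Omega$, and also $\Omega'=\Lambda'\Omega_{E'}$.
Thus a.e.\ $\chi(\omega)$ agrees with an element of $\Lambda'$ on any given finite set, that is, $\chi(\omega)\in L$.
For $g\in N$ we get $g|_J=\chi(g\omega)^{-1}\chi(\omega)\in L$.
The subgroup $N/P<L$ meets $L_E$ trivially, so it is discrete.

Let $m$ be the image under $\chi$ of the measure of $\Omega'/P$.
It is left invariant under a dense subgroup of $L$, and $m(L_E)=\mu(\Omega_E/P)$ is finite and positive.
So $m$ is a left Haar measure.
It is right invariant under $N/P$.
Since $\Omega'/N$ embeds in $\Omega/\Delta$, the right action of $N/P$ has a fundamental domain of finite measure.
Thus $N/P$ is a lattice, and in particular $L$ is unimodular.

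By Lemma~\ref{parabolic}(b), $N/P$ is torsion-free, so it meets every compact subgroup trivially.
Each $L_E$-orbit in $L/(N/P)$ therefore has measure $m(L_E)$.
So there are finitely many orbits, and the lattice is cocompact.
\end{proof}

\begin{prop} \label{criterion}
Let $1\neq t\in\Delta_{E_0}$.
Let $E_1,\ldots,E_k\supset E_0$ be finite sets such that the groups $\Delta_{E_j}$ are non-trivial, are normalized by $t$, and have trivial intersection.
Assume that for each $j$ the image of $t$ in $L(E_j)$ normalizes a compact open subgroup.
Then $t$ is untwisted.
\end{prop}

\begin{proof}
Fix $j$, use the notation above for $E=E_j$, and let $U<L$ be a compact open subgroup normalized by $t$.
The sets $\chi^{-1}(\ell U)$, $\ell\in L$, partition $\Omega'$.
They are permuted by $\Lambda'$, and also by $t$, because $\ell Ut^{-1}=\ell t^{-1}U$.
Their $\Lambda$-translates form a countable partition $\zeta_j$ of $\Omega$ which is invariant under $\Lambda$ and $t$.

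For $\omega\in\Omega'$, the stabilizer in $\Lambda$ of the atom containing $\omega$ is the preimage in $\Lambda'$ of $\chi(\omega)U\chi(\omega)^{-1}$.
Since $\Omega'=\Lambda'\Omega_E$, the group $\Lambda_{\psi(\omega)E}$ is the preimage in $\Lambda'$ of $\chi(\omega)L_E\chi(\omega)^{-1}$.
These two groups are commensurable. By $\Lambda$-equivariance the same holds for a.e.\ $\omega\in\Omega$.

It follows that the stabilizer of the atom of $\zeta_1\vee\cdots\vee\zeta_k$ containing $\omega$ is commensurable with $\Lambda_{\psi(\omega)(E_1\cup\cdots\cup E_k)}$.
This group is finite by Lemma~\ref{index}.
\end{proof}

We verify the last assumption of Proposition~\ref{criterion} by means of the following consequence of the theory of Willis.

\begin{lemma} \label{tidy}
Let $L$ be a totally disconnected locally compact group, and let $t\in L$ centralize a cocompact subgroup.
Then $t$ normalizes a compact open subgroup.
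\end{lemma}

\begin{proof}
By \cite[Theorem~1]{willis} there is a compact open subgroup $U$ such that, with $U_\pm=\bigcap_{n\geq0}t^{\pm n}Ut^{\mp n}$,
we have $U=U_+U_-$ and the two increasing unions $\bigcup_{n\geq0}t^{\pm n}U_\pm t^{\mp n}$ are closed.
Set $V_n=t^nU_+t^{-n}$ and $V=\bigcup_nV_n$.
By Baire's theorem the $V_n$ are eventually open in $V$, so each compact subset of $V$ lies in one of them.

Suppose $V_1\neq V_0$, and choose $u_n\in V_n-V_{n-1}$ for each $n\geq1$.
Then $tu_nt^{-1}u_n^{-1}\in V_{n+1}-V_n$.
But the conjugacy class of $t^{-1}$ is relatively compact, so these commutators lie in a compact subset of $V$. This is a contradiction.
Hence $t$ normalizes $U_+$. In the same way it normalizes $U_-$, and therefore $U$.
\end{proof}

\section{Super-rigidity} \label{s:final}

Let $\Gamma$ virtually embed in $\Mod(S)$, and let $\Delta\lhd\Gamma$ be a finite index normal subgroup identified with a subgroup of $G^0$.
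An element of infinite order which commutes with a connecting element is connecting.
In particular, non-zero powers of connecting elements are connecting.
A commuting chain between two elements of $\Delta$ may be taken inside $\Delta$, by raising its intermediate terms to the power $[\Gamma:\Delta]$.

\begin{theorem} \label{central}
Assume that some maximal split subgroup $Q_0\lneq\Delta$ has a central element $t$ which is connecting in $\Gamma$.
Let $\Gamma\acts X$ be a free action in which every element of infinite order is ergodic.
Then both conclusions of Theorem~\ref{main} hold for this action.
\end{theorem}

\begin{proof}
We claim that there is a finite set $E\ni Q_0$ such that $\Delta_E$ is non-trivial and the intersection of its $Q_0$-conjugates is trivial.
Suppose not, and let $1\neq u\in Q_0$.
Let $P$ be the intersection of all members of $\calQ$ containing $u$.
It is normalized by $C(u)$, and by Lemma~\ref{parabolic}(a) it equals $\Delta_E$ for some finite $E\ni Q_0$.
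So the intersection $R$ of the $Q_0$-conjugates of $P$ is non-trivial.
The group $N(R)$ contains $Q_0$, and it is split by Lemma~\ref{splitcrit}, since $t$ centralizes $R$.
Thus $N(R)=Q_0$.
As $R$ is a parabolic normal subgroup of $P$, Lemma~\ref{parabolic}(d) gives
\[ C(u)<N(P)<N(R)=Q_0. \]
So $Q_0$ contains the centralizer of each of its non-trivial elements.
Since $t$ is connecting, $Q_0$ contains all conjugates of $t$.
These commute with $t$, and hence with each other.
They generate an abelian normal subgroup of $\Delta$, which is central by Lemma~\ref{parabolic}(f).
Then $\Delta$ is split, contrary to the maximality of $Q_0$. This proves the claim.

By Lemma~\ref{parabolic}(a), there are finitely many $Q_0$-translates $E_1,\ldots,E_k$ of $E$ with $\bigcap_j\Delta_{E_j}=1$.
Let $\Omega$ be the coupling of a stable orbit equivalence between $\Gamma\acts X$ and a free ergodic action of a group $\Lambda$.
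Apply \S\ref{s:completion} with $E_0=\{Q_0\}$, so that $\Delta_{E_0}=Q_0$.
The element $t$ centralizes each $\Delta_{E_j}$, and its image in $L(E_j)$ is central in the cocompact lattice given by Proposition~\ref{completion}.
By Lemma~\ref{tidy} and Proposition~\ref{criterion}, $t$ is untwisted.
Proposition~\ref{propagate} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $t\in\Delta$ be a non-zero power of $z$.
The group $C(t)$ virtually contains the centralizer of $z$ in $\Gamma$, so it is split and lies in some $Q_0\in\calQ$.
By assumption $Q_0$ is commensurable with the centralizer of $z$.
Hence $Q_0\neq\Delta$, and $t$ has finitely many conjugates in $Q_0$.
These generate a normal subgroup of $Q_0$ whose center has finite index.
By Lemma~\ref{parabolic}(f), $t$ is central in $Q_0$, and Theorem~\ref{central} applies.
\end{proof}

\begin{lemma} \label{bigcentralizer}
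Let $t\in\Delta$ be connecting, and assume that $\Delta$ has trivial center.
Then some commuting chain of non-trivial elements of $\Delta$ joins $t$ to an element $u$ for which $C(u)$ is non-amenable.
\end{lemma}

\begin{proof}
Otherwise, by (M4), every element on such a chain has an abelian centralizer.
By induction along the chain, all these elements commute with $t$.
So the conjugates of $t$ generate an abelian normal subgroup of $\Delta$, and it is central by Lemma~\ref{parabolic}(f).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nosquare}]
The center of $\Delta$ is a torsion-free abelian normal subgroup of $\Gamma$, so it is trivial.
Lemma~\ref{bigcentralizer} gives a connecting element $u\in\Delta$ for which $C(u)$ is split.
By Corollary~\ref{maxsplit}, $C(u)$ lies in some $Q_0=N(P)\in\calQ$ with $P\neq1$ and $C(P)$ non-amenable.
Since $\Delta$ does not contain $F_2\times F_2$, (M4) shows that $P$ is abelian.
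So $P$ is central in $Q_0$, and in particular $Q_0\neq\Delta$.
A non-trivial element of $P$ commutes with $u$, hence it is connecting. Theorem~\ref{central} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{twists}]
Set $\Delta=\Gamma\cap G^0$ and let $t\in\Delta$ be a non-zero power of the twist about $c$.
It is connecting, and it is central in $\Delta_c$.
The hypotheses imply that $\Delta_c\neq\Delta$, that $c$ is the only curve fixed by $\Delta_c$, and that two members of $\calC$ disjoint from $c$ cross each other.
So $\Delta_c$ is non-abelian, and by (M4) it is split.
It therefore lies in some $Q_0=N(P)=\Delta_{r(P)}$ as in Corollary~\ref{maxsplit}.
If $r(P)$ were empty, then $P$ would contain a pseudo-Anosov class of $S$ and $C(P)$ would be amenable, by (M3).
So $r(P)=\{c\}$ and $Q_0=\Delta_c$. Theorem~\ref{central} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{graph}]
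By a theorem of Liu \cite{liu}, $\Gamma$ virtually embeds in a right-angled Artin group, hence in a mapping class group.
We use some standard facts on $3$-manifold groups, for which see \cite{AFW}.
The group $\Gamma$ is torsion-free. It is coherent, so it does not contain $F_2\times F_2$.
Its action on the tree of the JSJ decomposition is acylindrical and non-elementary, so it has no infinite abelian normal subgroup.
The regular fibers at two adjacent vertices of the tree lie in the abelian edge group, so a regular fiber is connecting.
Thus Corollary~\ref{nosquare} applies.

A separating torus gives a splitting $\Gamma=\Gamma_1*_{\bbZ^2}\Gamma_2$ in which the edge group has index at least $2$ in one factor and infinite index in the other.
By acylindricity, finitely many conjugates of the edge group intersect trivially.
For such an amalgam, Ioana \cite[Theorem~1.1]{ioana} proved that $L^\infty(X)\rtimes\Gamma$ has a unique Cartan subalgebra up to unitary conjugacy, for every free ergodic action.
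An isomorphism of crossed products therefore yields an orbit equivalence \cite{singer}, and hence a conjugacy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{twosided}]
Apply \S\ref{s:completion} to the coupling of the stable orbit equivalence, with $E_0=\emptyset$.
We first show that every $L(E)$ is discrete.
Let $E\subset E'\subset J$ with $E'$ finite.
The group $\Lambda_{E'}$ is infinite by Lemma~\ref{index}, and it preserves the image of $\Omega_{E'}$ in $Y$.
So this image is conull, and $\mu(\Omega_{E'}/\Delta_{E'})\geq\mu(Y)$.
Since $\Delta_{E'}=\Delta_E$, inequality (\ref{covolume}) bounds $[\Lambda_E:\Lambda_{E'}]$ independently of $E'$.
Thus the open subgroup $L_E$ is finite.

For $1\neq u\in\Delta$ let $R(u)$ be the intersection of all the non-trivial groups $\Delta_E$, with $E$ finite, which are normalized by $u$.
By Lemma~\ref{parabolic}(a) it is the intersection of finitely many of them.
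If $R(u)=1$ for some connecting $u$, then Propositions~\ref{criterion} and \ref{propagate} finish the proof.

Suppose instead that $R(u)\neq1$ for every connecting $u\in\Delta$.
If two such elements $u$ and $u'$ commute, then $u'$ normalizes $R(u)$.
So $R(u')<R(u)$, and by symmetry the two groups are equal.
Fix a connecting $t\in\Delta$. It follows that $R=R(t)$ is normal in $\Delta$.

The group $\Delta$ is non-amenable and not split, so its center is trivial. Let $u$ be given by Lemma~\ref{bigcentralizer}.
Then $u$ lies in some $Q=N(P)\in\calQ$ as in Corollary~\ref{maxsplit}, and so $R=R(u)<Q$.
Thus $R\cap P$ is a parabolic normal subgroup of $R$, and by Lemma~\ref{parabolic}(d) it is normal in $\Delta$.
If $R\cap P\neq1$, it is a non-trivial normal subgroup of $\Delta$ centralized by $C(P)$.
If $R\cap P=1$, then $P$ centralizes $R$, because the two groups normalize each other.
In both cases $\Delta$ is split by Lemma~\ref{splitcrit}, a contradiction.
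\end{proof}

\end{document}
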